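\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[mathscr]{euscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}

\newcommand{\Sa}[1]{\ensuremath{\mathscr{#1}}}
\newcommand{\Sh}[1]{\ensuremath{\mathscr{#1}^{\mathrm{Sh}}}}
\newcommand{\Sq}[1]{\ensuremath{\mathscr{#1}^{\square}}}
\newcommand{\Cal}[1]{\ensuremath{\mathcal{#1}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\valp}{\mathrm{Val}_p}
\newcommand{\zp}{(\Z_p,+,\valp)}
\newcommand{\jac}{\mathbf{d}}

\begin{document}
\title[A trichotomy for locally compact dp-minimal structures]{A trichotomy theorem for locally compact dp-minimal structures}
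\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a $p$-adic analogue of the Peterzil--Starchenko trichotomy theorem.
Consider a dp-minimal structure on a perfect locally compact metric space, in which the balls are uniformly definable and infinite definable unary sets have interior.
We show that near each point the structure is trivial, or is linear, or defines a local field of characteristic zero.
No group, ambient field, or differentiability is assumed.
It follows that a dp-minimal expansion of $\zp$ is either piecewise linear or defines the field $\Q_p$, as conjectured by Walsberg.
We deduce a dichotomy for the completions of dp-minimal expansions of $(\Z,+)$ which define a valuation.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
We show that Zilber's trichotomy holds for dp-minimal structures on locally compact spaces, and that the fields which arise are $\R$ and the finite extensions of the fields $\Q_p$.
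\medskip

\noindent
The problem comes from the classification of dp-minimal expansions of $(\Z,+)$.
Walsberg~\cite{W} found the first ``non-modular'' examples and studied them through their completions.
If the expansion defines a dense cyclic group order, the completion is o-minimal.
The theorem of Peterzil and Starchenko~\cite{PS} then says that it is linear or defines $\R$.
If the expansion defines the $p$-adic valuation, the completion is a dp-minimal expansion of $\zp$, and no such theorem was available.
Walsberg conjectured that in this case non-modularity is equivalent to definability of a copy of $\Q_p$ \cite[Section~1]{W}.
We prove the missing theorem, and like Peterzil and Starchenko we do not start from a group.
\medskip

\noindent
Let $(M,d)$ be a locally compact metric space without isolated points.
We consider structures $\Sa M$ on $M$ satisfying the following.
\begin{enumerate}[label=(H\arabic*)]
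\item The ternary relation $d(x,y) \le d(x,z)$ is definable.
\item $\Sa M$ is dp-minimal.
\item Every infinite definable subset of $M$ has interior.
\end{enumerate}
On the ordered real line (H3) is o-minimality.
We impose it only on $\Sa M$, not on elementary extensions.
Examples are the o-minimal expansions of $(\R,+,<)$, the $P$-minimal expansions of finite extensions of $\Q_p$ (see \cite{ADHMS} for (H2)), and all reducts of these which satisfy (H1).
\medskip

\noindent
Adapting \cite{PS}, we call $a \in M$ \textbf{non-trivial} if there are an open neighbourhood $U$ of $a$ and a continuous definable $F : U^2 \to M$ such that $F(b,\cdot)$ and $F(\cdot,b)$ are open embeddings for all $b \in U$.
Corollary~\ref{cor:trivial} justifies the name.
We say that $\Sa M$ is \textbf{linear at $a$} if a definable open neighbourhood $V$ of $a$ can be identified homeomorphically with an open neighbourhood of $0$ in a locally compact abelian group, so that the relation $x+y=z$ on $V$ is definable and every definable function from an open $O \subseteq V^n$ to $V$ is affine near each point of a dense subset of $O$.

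\begin{main}
\label{thm:A}
Suppose $\Sa M$ satisfies \textup{(H1)--(H3)} and $a \in M$.
Then exactly one of the following holds.
\begin{enumerate}
\item The point $a$ is trivial.
\item $\Sa M$ is linear at $a$.
\item Some open neighbourhood of $a$ carries a definable field structure with which it is topologically isomorphic to $\R$ or to a finite extension of some $\Q_p$.
\end{enumerate}
Suppose that $(2)$ holds and no neighbourhood of $a$ is homeomorphic to $\R$.
Then a compact open neighbourhood of $a$ is a definable profinite abelian group $G$, and every nowhere dense definable subset of $G^n$ is covered by finitely many cosets of closed nowhere dense definable subgroups.
\end{main}

\noindent
We reduce the case of points with a neighbourhood homeomorphic to $\R$ to \cite{PS}.
Our contribution is the remaining case, which includes all ultrametric spaces.
Neither a prime nor a bound on the branching of the balls appears in the hypotheses.
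Both are produced by the proof.
\medskip

\noindent
Over $\zp$ condition (H3) is automatic and we get a global statement.
Modularity is left undefined in \cite{W}.
Theorem~\ref{thm:B} proves the conjecture with the concrete meaning given in $(1)$.

\begin{main}
\label{thm:B}
Let $\Sa Y$ be a dp-minimal expansion of $\zp$.
Then exactly one of the following holds.
\begin{enumerate}
\item Every definable subset of every $\Z_p^n$ is a finite union of relatively open subsets of affine subspaces of $\Q_p^n$, and $\Sa Y$ defines no infinite field.
\item An open subset of $\Z_p$ carries a definable field structure with which it is topologically isomorphic to $\Q_p$.
\end{enumerate}
In the second case $\Sa Y$ is interdefinable with the structure induced on $\Z_p$ by a dp-minimal expansion $\Sa K$ of $(\Q_p,+,\times)$ and an isomorphism from $(\Z_p,+)$ onto a $\Sa K$-definable group.
\end{main}

\noindent
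We return to the integers.
A strictly decreasing chain $\Z = A_0 \supset A_1 \supset \cdots$ of subgroups gives a \textbf{generalized valuation} $v(k) = \sup\{n : k \in A_n\}$, and $(\Z,+,v)$ is dp-minimal by Clausen~\cite{Cl}.
Alouf~\cite{Al} conjectured that every proper dp-minimal expansion of $(\Z,+)$ defines $<$, a dense cyclic group order, or a generalized valuation.
The first family contains only Presburger arithmetic \cite{ADHMS}, and the second has o-minimal completions \cite{W}.
Theorem~\ref{thm:C} treats the third.
The completion $\Sq Z$ is a structure on $G = \varprojlim \Z/A_n$ whose definition is recalled in Section~\ref{section:integers}.

\begin{main}
\label{thm:C}
Let $\Sa Z$ be a dp-minimal expansion of $(\Z,+,v)$ for a generalized valuation $v$.
Then exactly one of the following holds.
\begin{enumerate}
\item Every $\Sq Z$-definable function $G^n \to G$ is locally affine on a dense open set, and every nowhere dense $\Sq Z$-definable subset of $G^n$ is covered by finitely many cosets of closed nowhere dense subgroups.
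\item There is a prime $p$ such that $[A_n : A_{n+1}]$ is a bounded power of $p$ for all large $n$, and $\Sq Z$ defines a copy of the topological field $\Q_p$ on an open subset of $G$.
In particular the Shelah expansion of a highly saturated elementary extension of $\Sa Z$ interprets $\Q_p$.
\end{enumerate}
\end{main}

\noindent
We describe earlier work.
Maalouf~\cite{Ma} and Delon and Maalouf~\cite{DM} construct groups in non-trivial geometric $C$-minimal structures under additional hypotheses.
(The field $\Q_p$ is not $C$-minimal.)
Castle and Hasson~\cite{CH} construct a locally linear type-definable abelian group in non-trivial topologically $1$-based structures from a large class of t-minimal theories.
Section~\ref{section:linear} is a compact counterpart of their theorem.
These results do not produce fields.
The work of Leenknegt~\cite{Le} on reducts of $p$-adic fields, the differentiability theorem of Kuijpers and Leenknegt~\cite{KL}, and the trichotomy of Castle, Hasson, and Ye~\cite{CHY} for strongly minimal structures definable in algebraically closed valued fields all take place inside a given field.
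For archimedean ordered groups, Walsberg~\cite{W2} has recently derived a dichotomy between linearity and field structure from the o-minimal one.
\medskip

\noindent
As in \cite{HZ,PS}, our field consists of slopes of curves through a point.
The difficulty is to make sense of slopes with neither an order nor an ambient field.
We first show that definable families of functions are generically families of isometries, after a change of coordinates.
This gives an invariant measure, and so a real-valued Jacobian.
A non-linear family yields Jacobians tending to zero, and dp-minimality then forces the balls to have bounded branching.
Hence infinitesimal balls have compact quotients.
These turn out to be abelian groups on which definable $1$-Lipschitz functions generically induce homomorphisms, in the spirit of Pansu's differentiation theorem~\cite{Pa}.
The resulting endomorphisms form an open subring of the desired field.
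\medskip

\noindent
Sections~\ref{section:conventions} and~\ref{section:prelim} contain background, and Section~\ref{section:generic} develops the tame topology that we need.
In Section~\ref{section:loops} we attach a valued loop to a non-trivial point and state the dividing line.
Its two sides are treated in Sections~\ref{section:linear} and~\ref{section:field}.
We prove Theorem~\ref{thm:A} in Section~\ref{section:proof} and Theorems~\ref{thm:B} and~\ref{thm:C} in Section~\ref{section:integers}.
Section~\ref{section:questions} raises two questions.

\section{Notation and conventions}
\label{section:conventions}
\noindent
Definable sets may involve parameters.
Given a function $F(t,x)$ we write $F_t$ for $F(t,\cdot)$, and given a set $X$ of pairs we write $X_t$ for its fibre over $t$.
Two sets or functions have the same \textbf{germ} at $c$ if they agree on a neighbourhood of $c$.
\medskip

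\noindent
By (H1) the topology has a definable basis, so topological notions are definable uniformly in families.
By (H3) a definable subset of $M$ has finite boundary.
Nonempty open sets are uncountable, so (H3) also shows that \emph{a countable definable subset of $M$ is finite}.
We write $a \sim b$ if some definable homeomorphism between open subsets of $M$ takes $a$ to $b$.
\medskip

\noindent
A function between open subsets of abelian topological groups is \textbf{affine near $b$} if it is continuous near $b$ and $f(x+y-z) = f(x)+f(y)-f(z)$ for all $x,y,z$ near $b$.
A definable abelian topological group $G$ on a compact open subset of $M$ is \textbf{linear} if
\begin{enumerate}[label=(L\arabic*)]
\item every definable function from an open $O \subseteq G^n$ to $G$ is affine near each point of a dense subset of $O$, and
\item every nowhere dense definable subset of $G^n$ is covered by finitely many cosets of closed nowhere dense definable subgroups of $G^n$.
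\end{enumerate}
Both properties pass to open subgroups.

\section{Background}
\label{section:prelim}

\subsection{Dp-minimality}
Let $\Cal X,\Cal Y$ be families of subsets of $M$.
A \textbf{$k$-grid} consists of $X_1,\ldots,X_k \in \Cal X$, $Y_1,\ldots,Y_k \in \Cal Y$, and points $p_{ij}$ such that
\[ p_{ij} \in X_{i'} \Longleftrightarrow i = i' \qquad\text{and}\qquad p_{ij} \in Y_{j'} \Longleftrightarrow j = j'. \]
A structure is \textbf{dp-minimal} if no two definable families of unary sets have $k$-grids for all $k$; see \cite{SiBook}.
This passes to elementary extensions, and to the structures induced on definable subsets and definable quotients of the domain.
The \textbf{Shelah expansion} $\Sh N$ of $\Sa N$ is obtained by naming all externally definable sets.
Fact~\ref{fact:shelah} is a standard consequence of \cite{Sh}; see \cite[Section~3]{W}.

\begin{fact}
\label{fact:shelah}
The Shelah expansion of a dp-minimal structure is dp-minimal.
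\end{fact}

\noindent
Lemma~\ref{lem:germs} goes back to Simon~\cite[Lemma~2.9]{Si} for linear orders, see also \cite{JSW}.
We include a proof.

\begin{lem}
\label{lem:germs}
Assume \textup{(H1)} and \textup{(H2)}.
Let $(X_b)$ be a definable family of subsets of $M$ and $c \in M$.
\begin{enumerate}
\item The $X_b$ have only finitely many germs at $c$.
\item If $q$ is an ultrafilter converging to $c$ then $\{b : X_b \in q\}$ is definable.
\item There are ultrafilters $q_1,\ldots,q_m$ converging to $c$ such that any $X_b$ which belongs to all of them is a neighbourhood of $c$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose $(1)$ fails.
Remove $c$ from each set and take an infinite subfamily with distinct germs.
Some nonprincipal ultrafilter $q_0$ converging to $c$ divides it into two nonempty parts, one of which is infinite.
Take $X_0$ from the other part and repeat with the infinite part.
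We obtain $X_i$ and $q_i$ such that exactly one of $X_i,X_j$ belongs to $q_i$ whenever $i<j$.
By Ramsey's theorem we may suppose that the truth value of $X_i \in q_j$ is the same for all $i<j$.
Then $Z_i := X_{2i} \triangle X_{2i+1}$ belongs to $q_{2j}$ if and only if $i=j$.
Fix $k$.
For each $i \le k$ the set $Z_i \setminus \bigcup_{j \le k, j \ne i} Z_j$ accumulates at $c$.
So there are $k$ disjoint annuli about $c$, each of which meets all of these sets.
This gives a $k$-grid, contradicting (H2).

Having a given germ is a definable condition on $b$, so $(2)$ follows from $(1)$.
For $(3)$ choose, for each germ which is not that of a neighbourhood, an ultrafilter converging to $c$ which contains its complement.
\end{proof}

\subsection{Two classical theorems}
Fact~\ref{fact:ps} is the Peterzil--Starchenko theorem \cite[Theorems~1.1 and~1.2]{PS}, specialized to the real line.

\begin{fact}
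\label{fact:ps}
Consider an o-minimal expansion of $(\R,<)$.
Suppose $a$ lies in an open interval $I$ and some continuous definable $I^2 \to \R$ is strictly monotone in each variable.
Then either an open interval about $a$ is a definable ordered field, or an interval about $a$ is a definable group-interval on which all definable functions are piecewise affine.
\end{fact}

\noindent
By Dedekind completeness such a field is isomorphic to $\R$, and such a group-interval is isomorphic to an interval in $(\R,+)$.
For Fact~\ref{fact:local} see \cite[Chapter~I]{We}.

\begin{fact}
\label{fact:local}
A non-discrete, totally disconnected, locally compact field is topologically isomorphic to a finite extension of some $\Q_p$ or to some $\F_q((t))$.
\end{fact}

\section{Generic points}
\label{section:generic}
\noindent
\textbf{In Sections~\ref{section:generic}--\ref{section:field} we assume that $\Sa M$ satisfies (H1)--(H3), that $M$ is compact, and that for each $x \in M$ the function $d(x,\cdot)$ is locally constant on a punctured neighbourhood of $x$.}
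The last condition holds when $d$ is an ultrametric.
\medskip

\noindent
A \textbf{disc} centred at $x$ is an open set of the form $\{y : d(x,y) \le d(x,z)\}$ with $z \ne x$.
A \textbf{box} is a product of discs.
The discs form a definable family of clopen sets, and the sufficiently small discs centred at $x$ form a decreasing sequence which is a neighbourhood basis at $x$.
There are only countably many clopen sets, and each is a finite union of discs.
\medskip

\noindent
The first three lemmas below are analogues of results of Simon and Walsberg~\cite{SW}, who assume a definable uniformity.
Here they follow from the Baire category theorem.

\begin{lem}
\label{lem:boundary}
Every definable $X \subseteq M^n$ has nowhere dense boundary.
So if countably many definable sets cover an open set, then the union of their interiors is dense in it.
\end{lem}

\begin{proof}
The second claim follows from the first by Baire's theorem.
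We prove the first by induction, the case $n=1$ being (H3).
Let $X \subseteq M^n \times M$ and let $U \times V$ be a box.
For each $y \in U$ there is a disc $B \subseteq V$ which is contained in $X_y$ or disjoint from it.
By induction a single $B$ and a single alternative work for all $y$ in some box $U' \subseteq U$.
Then $U' \times B$ misses the boundary of $X$.
\end{proof}

\noindent
In each argument we fix a reduct of $\Sa M$ in a countable language in which the relation in (H1), every disc, and the given data are $\emptyset$-definable.
The term ``$\emptyset$-definable'' refers to this reduct.
A tuple $a \in M^n$ is \textbf{generic} if it lies in the interior of every $\emptyset$-definable set containing it.
Genericity over a tuple $b$ is defined by naming $b$.
\medskip

\noindent
By Lemma~\ref{lem:boundary} the generic tuples are comeager, and by (H3) only countably many points of $M$ are not generic.
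A $\emptyset$-definable set which is dense in an open set contains the generic points of that set.
Genericity is preserved by $\emptyset$-definable homeomorphisms between open sets.
Finally, \emph{$(a,b)$ is generic if and only if $a$ is generic and $b$ is generic over $a$}.
The forward direction is immediate.
Conversely, suppose $(a,b)$ lies in a $\emptyset$-definable $X$.
Then $X_a$ contains a box $B$ about $b$, and $\{y : B \subseteq X_y\}$ is a neighbourhood of $a$.
We use these remarks freely.

\begin{lem}
\label{lem:equiv}
Let $E$ be a $\emptyset$-definable equivalence relation on an open $O \subseteq M^n$.
Suppose $a \in O$ is generic and the class of $a$ is not a neighbourhood of $a$.
Then there are $i$ and a disc $B \ni a_i$ such that the tuples obtained from $a$ by varying the $i$th coordinate in $B$ are pairwise inequivalent.
\end{lem}

\begin{proof}
Suppose that for each $i$ there is a disc $B_i \ni a_i$ such that varying the $i$th coordinate of $a$ in $B_i$ does not change the class.
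The same then holds for each point of some box about $a$ inside $\prod_i B_i$.
Changing one coordinate at a time, we see that this box lies in a single class, a contradiction.
So after naming all coordinates but one we may suppose $n=1$.

If the class of $a$ contained a disc it would be $\emptyset$-definable, hence a neighbourhood of $a$.
So it is finite, and some disc $B_0$ meets it only in $a$.
The set of points of $B_0$ which are equivalent to no other point of $B_0$ is $\emptyset$-definable, so it contains a disc about $a$.
\end{proof}

\begin{lem}
\label{lem:local}
Let $F$ be a $\emptyset$-definable function from an open subset of $M^k \times M$ to $M$, and let $(t,a)$ be a generic point of its domain.
Then $F$ is continuous on a box $U \times B$ about $(t,a)$ such that the maps $F_s|_B$, $s \in U$, are either all constant or all open embeddings.
\end{lem}

\begin{proof}
The preimage of each disc is $\emptyset$-definable, so $F$ is continuous at $(t,a)$.
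The set of points of continuity is $\emptyset$-definable, so $F$ is continuous near $(t,a)$.
By Lemma~\ref{lem:equiv} over $t$, the map $F_t$ is constant or injective on a small disc $B \ni a$.
In the second case $F_t(B)$ has finite boundary.
The preimage of this boundary in $B$ is finite and definable over $t$, so it omits $a$.
Hence $F_t$ is an open embedding on a smaller disc about $a$.
In either case the same holds for all $s$ near $t$, as $t$ is generic.
\end{proof}

\begin{cor}
\label{cor:trivial}
Suppose $f$ is a $\emptyset$-definable function from an open subset of $M^n$ to $M$, and $a$ is a generic point of its domain whose coordinates are trivial.
Then $f$ depends on at most one variable near $a$.
\end{cor}

\begin{proof}
Otherwise, by Lemma~\ref{lem:local}, fixing all but two variables (say the first two) gives a continuous $F$ which is an open embedding in each variable near $(a_1,a_2)$.
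Let $\gamma = F(a_1,\cdot)^{-1} \circ F(\cdot,a_2)$.
Then $F(x,\gamma(y))$ shows that $a_1$ is non-trivial.
\end{proof}

\noindent
The next lemma is where our setting departs from the o-minimal one.

\begin{lem}
\label{lem:no-order}
Let $\preceq$ be a $\emptyset$-definable total preorder on an open $O \subseteq M^n$.
Then the class of each generic $a \in O$ is a neighbourhood of $a$.
\end{lem}

\begin{proof}
Suppose not.
By Lemma~\ref{lem:equiv} we may suppose that $n=1$ and that $\preceq$ is a linear order on a disc $O$.
Choose a disc $B_1 \subseteq O$ about $a$ which meets the finite boundary of $\{y : y \preceq a\}$ at most in $a$.
By genericity there is a disc $B_2 \subseteq B_1$ such that, for each $x \in B_2$, the boundary of $\{y : y \preceq x\}$ meets $B_1$ at most in $x$.
So $\{y \in B_2 : y \preceq x\}$ is closed for all $x \in B_2$.
By compactness every disc in $B_2$ has a least element.
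These least elements form a countable definable set which is dense in $B_2$.
This contradicts (H3).
\end{proof}

\begin{lem}
\label{lem:constant-germ}
Let $\Gamma$ be an interpretable linear order, $O \subseteq M^k$ be open, $B$ be a neighbourhood of $c \in M$, and $w : O \times B \to \Gamma$ be definable.
Then the germ of $w_s$ at $c$ is a locally constant function of $s$ on a dense open subset of $O$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:germs}$(3)$ to the sets $X_{s,t} = \{x \in B : w_s(x) \le w_t(x)\}$.
For each of the resulting ultrafilters $q_i$, the relation $X_{s,t} \in q_i$ is a definable total preorder on $O$.
If $s,t$ are equivalent for all of these preorders, then $w_s$ and $w_t$ have the same germ at $c$.
Name the preorders and apply Lemma~\ref{lem:no-order}.
\end{proof}

\section{Valued loops}
\label{section:loops}
\noindent
A \textbf{valuation} on a clopen $W \subseteq M$ is a surjection $v : W^2 \to \N \cup \{\infty\}$ such that $2^{-v}$ is an ultrametric inducing the topology and the relation $v(x,y) \le v(z,w)$ is definable.
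We then regard $(\N \cup \{\infty\},<)$ as an imaginary sort.
The \textbf{ball of level $n$} about $x$ is $B_n(x) = \{y : v(x,y) \ge n\}$.
The words ``isometry'' and ``$1$-Lipschitz'' refer to $2^{-v}$.

\begin{lem}
\label{lem:rigid}
Let $v$ be a valuation on $W$, let $F$ be a $\emptyset$-definable function from an open subset of $M^k \times M$ to $W$, and let $(t,a)$ be a generic point of its domain.
Then there is a box $U \times B$ about $(t,a)$ such that, for all $x,y \in B$, the value $v(F_s(x),F_s(y))$ does not depend on $s \in U$.
\end{lem}

\begin{proof}
As $t$ is generic over $a$, Lemma~\ref{lem:constant-germ} shows that the germ at $a$ of $x \mapsto v(F_s(x),F_s(a))$ is the same for all $s$ near $t$.
Choose $t'$ near $t$ and generic over $(t,a)$.
For some disc $B_1 \ni a$, the pair $(s,y) = (t,a)$ satisfies
\[ v(F_s(x),F_s(y)) = v(F_{t'}(x),F_{t'}(y)) \quad\text{for all } x \in B_1. \]
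As $(t,a)$ is generic over $t'$, this holds on a box $U \times B$ about $(t,a)$ with $B \subseteq B_1$.
\end{proof}

\subsection{Existence}
A \textbf{valued loop} is a clopen $W \subseteq M$ with a valuation $v$ and a definable binary operation $(x,y) \mapsto xy$ which has a two-sided identity $e$ and preserves $v$ in each variable.
Associativity is not assumed.
\medskip

\noindent
An isometric self-embedding of a compact metric space is onto.
So we may define $x \backslash y$ and $y/x$ by $x(x \backslash y) = y = (y/x)x$, and these operations are also isometries in each variable.
We write $v(h)$ for $v(h,e)$.
All points of $W$ are $\sim$-equivalent, and each $B_n(e)$ is a valued loop with valuation $v-n$.

\begin{prop}
\label{prop:loop}
If $a$ is non-trivial then there is a valued loop whose points are $\sim$-equivalent to $a$.
\end{prop}

\begin{proof}
Let $F : U^2 \to M$ witness non-triviality, with $U$ a disc.
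As $x \sim F(x,y) \sim y$, every point of $F(U^2)$ is equivalent to $a$.

We first find a valuation.
The set $F(U,x)$ is clopen, hence $\emptyset$-definable, for each $x \in U$.
So it is independent of $x$ on a disc $B \subseteq U$ about a generic point.
Fix $s_0 \in U$ and define $\rho : B^2 \to U$ by $F(\rho(x,y),x) = F(s_0,y)$.
Then $\rho$ is continuous, as its graph is closed, and $\rho(x,y) = s_0$ if and only if $x=y$.
Let $D_0 \supset D_1 \supset \cdots$ be the sufficiently small discs centred at $s_0$.
Declare $x E_n y$ if
\[ \rho(x,z) \in D_m \Longleftrightarrow \rho(y,z) \in D_m \quad\text{for all } z \in B \text{ and } m<n. \]
The $E_n$ form a uniformly definable decreasing chain of equivalence relations on $B$.
Their classes are open, as each $\rho^{-1}(D_m)$ is a finite union of clopen rectangles.
Taking $z=y$ shows that $\bigcap_n E_n$ is equality.
By compactness the classes form a basis.
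After deleting repetitions, $v(x,y) = \sup\{n : xE_ny\}$ is a valuation on $B$.
We transport it to $W_0 = F(s_0,B)$ and name it.

Choose a generic $(s_1,x_1) \in F^{-1}(W_0)$.
By Lemma~\ref{lem:rigid}, applied in both variables, there is a box $U_1 \times B_1$ about this point on which $v(F(s,x),F(s,x'))$ is independent of $s$ and $v(F(s,x),F(s',x))$ is independent of $x$.
Let $W$ be a ball about $e := F(s_1,x_1)$ which lies in $F(U_1,x_1) \cap F(s_1,B_1)$.
Define a product of elements of $W$ by
\[ F(s,x_1) \cdot F(s_1,x) = F(s,x). \]
It has identity $e$ and preserves $v$ in each variable.
In particular $v(yz,y) = v(z,e)$, so it takes values in $W$.
Subtracting a constant from $v$ makes $W$ a valued loop.
\end{proof}

\subsection{Jacobians}
Let $W$ be a valued loop.
The proof of Lemma~\ref{lem:finite} follows that of \cite[Lemma~3.1]{JSW} for groups.

\begin{lem}
\label{lem:finite}
The finite members of a definable family of subsets of $W$ have bounded size.
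\end{lem}

\begin{proof}
Suppose $X$ is a finite member with distinct elements $p_1,\ldots,p_k$.
Choose $n$ such that $v(x,y)<n$ for all distinct $x,y \in X$, and distinct $h_1,\ldots,h_k \in B_n(e)$.
If $p_ih_j = xh_{j'}$ with $x \in X$, then $v(x,p_i) \ge n$, so $x = p_i$ and $j=j'$.
Hence the sets $B_n(p_i)$ and $Xh_j$ and the points $p_ih_j$ form a $k$-grid.
So $k$ is bounded.
\end{proof}

\noindent
The isometries of $W$ act transitively.
So each ball of level $n$ contains the same number $k_n \ge 2$ of balls of level $n+1$.
Let $\mu$ be the Borel probability measure which gives each ball of level $n$ mass $\mu_n = (k_0 \cdots k_{n-1})^{-1}$.
It is atomless and invariant under isometries.

\begin{lem}
\label{lem:jacobian}
Let $B$ be a ball and $f : B \to W$ be a $\emptyset$-definable function whose fibres have at most $\ell$ elements.
For each generic $a \in B$ there is a real $J_f(a) > 0$ such that, on some ball about $a$, the map $f$ is an open embedding which multiplies $\mu$ by $J_f(a)$.
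Furthermore $J_f(a) \le \ell\mu(f(B))/\mu(B)$ for some generic $a$.
\end{lem}

\begin{proof}
Choose $b \in W$ generic over $a$ and put $t = a/b$, so $(t,b)$ is generic.
Apply Lemma~\ref{lem:local} to $f$ and Lemma~\ref{lem:rigid} to $(s,x) \mapsto f(sx)$.
We get $r$ such that $f$ is an open embedding on $B_r(a)$ and, for $x \in B_r(b)$, the value $v(f(sx),f(sb))$ is independent of $s \in B_r(t)$.
Left multiplication by such an $s$ is a measure-preserving bijection $B_r(b) \to B_r(a)$, and $sb$ ranges over $B_r(a)$.
So for each $n$
\[ \mu\{ y \in B_r(a) : v(f(y),f(y_0)) \ge n \} \]
is independent of $y_0 \in B_r(a)$.
Take a ball $D \subseteq f(B_r(a))$ about $f(a)$.
The pushforward of $\mu|_{B_r(a)}$ gives equal mass to subballs of $D$ of equal level.
So it is a positive multiple of $\mu$ on $D$, which proves the first claim.

Two balls are nested or disjoint.
Hence the generic points of $B$, which have full measure, are covered by disjoint balls $B^i$ on each of which $f$ multiplies $\mu$ by some $J_f(a_i)$.
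The second claim follows from $\sum_i J_f(a_i)\mu(B^i) = \sum_i \mu(f(B^i)) \le \ell\mu(f(B))$.
\end{proof}

\subsection{The dividing line}
A \textbf{family of isometries} of $W$ is a continuous definable $\psi : U \times B \to W$, where $U \subseteq W^k$ is nonempty and clopen and $B$ is a ball, such that each $\psi_t$ preserves $v$.
For $u \in W$ and $t,t' \in U$ we define a $1$-Lipschitz map $\phi_{u,t,t'} : B \to W$ by
\[ \phi_{u,t,t'}(x) = (u\,\psi_{t'}(x))/\psi_t(x). \]
In an abelian group this is $u + \psi_{t'}(x) - \psi_t(x)$.
We say that $\psi$ is \textbf{transverse} if there is no box in $W \times U^2 \times B$ on which $\phi_{u,t,t'}(x)$ is independent of $x$.
The basic example is $\psi_t(x) = (1+pt)x$ on $(\Z_p,+)$.

\section{The linear case}
\label{section:linear}

\begin{prop}
\label{prop:group}
Let $W$ be a valued loop, and suppose that no valued loop on a subset of $W$ has a transverse family.
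Then some valued loop on a subset of $W$ is an abelian group.
\end{prop}

\noindent
The first step is the classical passage from the Reidemeister condition to a group.

\begin{proof}
The family $\psi_t(x) = tx$ is not transverse.
So there are $t_0 \in W$ and balls $U_1,U_2,B$ of a common level $r$ such that, for $u \in U_1$ and $t \in U_2$, the map $x \mapsto u(tx)$ on $B$ has the form $x \mapsto g(t_0x)$ with $g \in W$.
Two such maps which agree at one point are therefore equal.

The sets $B' = U_2B$ and $B'' = U_1B'$ are balls of level $r$.
Let $\Cal P$ be the set of bijections $B \to B'$ given by left multiplication by elements of $U_2$.
Let $\Cal Q$ be the set of bijections $B' \to B''$ given likewise by $U_1$.
Fix $P \in \Cal P$ and $Q \in \Cal Q$.
Each of the subsets $Q\Cal P$ and $\Cal QP$ of $\Cal Q\Cal P$ takes a given point of $B$ to every point of $B''$.
Hence $\Cal Q\Cal P = Q\Cal P = \Cal QP$.
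Put $\Cal G = Q^{-1}\Cal Q = \Cal PP^{-1}$.
Then $\Cal G\Cal G = Q^{-1}\Cal Q\Cal PP^{-1} = \Cal G$.
As $\Cal G$ contains the identity and is sharply transitive on $B'$, it is a group of isometries of $B'$.
For $g,g' \in \Cal G$ the value $v(g(y),g'(y))$ is independent of $y$, since $v(uy,u'y) = v(u,u')$.
So identifying $\Cal G$ with $B'$ by evaluation at a point gives a valued loop $G$ which is a group.

We now work in $G$.
The family $\psi_t(x) = xt$ is not transverse, so $xt't^{-1}x^{-1}$ is independent of $x$ on some box.
It follows that the centralizer of some $B_n(e)$ has interior.
It then contains $B_m(e)$ for some $m \ge n$, and $B_m(e)$ is abelian.
\end{proof}

\begin{prop}
\label{prop:linear}
Suppose the valued loop $G$ is an abelian group and has no transverse family.
Then $G$ is linear.
\end{prop}

\begin{proof}
We write $G$ additively and let $G_l = B_l(0)$.
Let $F$ be a $\emptyset$-definable function from an open subset of $G^k \times G$ to $G$.
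Say that $F$ \emph{splits} at a point if $F_s(x) - F_s(y)$ is independent of $s$ on a box about that point.
We claim that $F$ splits on a dense set, and hence at every generic point.
Let $U \times B$ be an arbitrarily small box about a generic $(t,a)$ as in Lemmas~\ref{lem:local} and~\ref{lem:rigid}.
If the $F_s$ are constant on $B$ then $F$ splits there.
Otherwise $\psi_s = F_s \circ (F_t|_B)^{-1}$ is a family of isometries on a ball inside $F_t(B)$.
As it is not transverse, $F$ splits at some point of $U \times B$.
This proves the claim.
\medskip

\noindent
Let $f$ be a $\emptyset$-definable function from an open $O \subseteq G^n$ to $G$ and let $a \in O$ be generic.
Let $\iota_i : G \to G^n$ be the $i$th coordinate inclusion.
If $b \in G$ is generic over $a$, then $(a - \iota_i(b),b)$ is generic, so $(s,x) \mapsto f(s + \iota_i(x))$ splits there.
Thus $f(x + \iota_i(h)) - f(x)$ is independent of $x$ near $a$, for all small $h$.
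Summing over $i$, we find $l$ such that $f(x+h) - f(x)$ is independent of $x \in a + G_l^n$ for all $h \in G_l^n$.
So $f$ is affine near $a$, which gives (L1).
\medskip

\noindent
We prove (L2) by induction.
A nowhere dense definable subset of $G$ is finite.
Let $X \subseteq G^n \times G$ be $\emptyset$-definable and nowhere dense.
Call $b \in X$ \emph{flat} if, for some $l,l'$, the set $(X-b) \cap (G_l^n \times G_{l'})$ is the graph of a continuous homomorphism $G_l^n \to G_{l'}$.
This is a definable condition.
If $y \in G^n$ is generic then $X_y$ is finite, as otherwise $X$ has interior.
Isolate a point of $X_y$ by a ball.
Near $y$, the part of $X$ with last coordinate in this ball is the graph of a $\emptyset$-definable function, which is affine near $y$.
So every point of $X$ above $y$ is flat.
The non-flat points therefore project to a nowhere dense subset of $G^n$, and are covered by induction.

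Let $\Cal E$ be the definable family of homomorphisms which witness flatness.
It is countable, since a witness is determined by $l$, $l'$, and the coset of $b$ modulo $G_l^n \times G_{l'}$.
For $h \in G^n$ the set $\{\epsilon(h) : \epsilon \in \Cal E,\ h \in \operatorname{dom}\epsilon\}$ is countable and definable, hence finite.
By Lemma~\ref{lem:finite} its size is at most some $\ell$ independent of $h$.
Two members of $\Cal E$ with different germs at $0$ agree only on a closed nowhere dense subgroup.
It follows that $\Cal E$ has at most $\ell$ germs at $0$.

Represent one of these germs by $\epsilon : G_l^n \to G$ and fix a coset $y_0 + G_l^n$.
Consider the flat points $(y,z)$ which have this germ and satisfy $y \in y_0 + G_l^n$.
On this definable set $z - \epsilon(y-y_0)$ is locally constant.
So it takes countably many, hence finitely many, values.
These points thus lie in finitely many cosets of the graph of $\epsilon$, which is a closed nowhere dense definable subgroup.
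There are finitely many germs and finitely many cosets of $G_l^n$, so we are done.
\end{proof}

\section{The non-linear case}
\label{section:field}

\begin{prop}
\label{prop:field}
Suppose the valued loop $W$ has a transverse family.
Then there is a finite extension $K$ of some $\Q_p$ such that every point of $W$ has arbitrarily small open neighbourhoods which are definable fields topologically isomorphic to $K$.
\end{prop}

\noindent
The proof occupies this section.
Fix a transverse family $\psi : U \times B \to W$ and let $r$ be the level of $B$.
If $(u,t,t')$ is generic then $\phi = \phi_{u,t,t'}$ is constant on no disc, as this would persist for nearby parameters.
So its fibres are finite, and by Lemma~\ref{lem:finite} their size is bounded independently of the parameters.
Multiplying on the right by $\psi_t(x)$ gives two identities, valid for all parameters and all $a,x \in B$:
\begin{align}
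v(\phi(x),u) &= v(\psi_{t'}(x),\psi_t(x)), \label{eq:small}\\
v(\phi(x),\phi(a)) &= v(u\,\psi_{t'}(x),\, u'\psi_t(x)), \quad\text{where } u' = \phi(a). \label{eq:angle}
\end{align}

\subsection{Bounded branching}

\begin{lem}
\label{lem:branching}
The sequence $(k_n)$ is bounded.
\end{lem}

\begin{proof}
Fix a generic $(u,t)$ and let $t'$ tend to $t$ through points generic over $(u,t)$.
By \eqref{eq:small} and uniform continuity of $\psi$, the measure of the image of $\phi_{u,t,t'}$ tends to zero.
So Lemma~\ref{lem:jacobian} gives $\phi_i = \phi_{u,t,t_i}$ and $a_i \in B$ such that $J_i := J_{\phi_i}(a_i)$ is strictly decreasing.
For $h \in B_r(e)$ put
\[ w_i(h) = v(\phi_i(a_ih),\phi_i(a_i)), \qquad S_{ij} = \{h : w_i(h) < w_j(h)\}. \]
The $S_{ij}$ belong to one definable family.
By Lemma~\ref{lem:germs} and Ramsey's theorem there are $i<j<l$ such that $S_{ij}$ and $S_{jl}$ agree on a ball $D$ about $e$.
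Shrinking $D$, for all large $n$ we have
\[ \mu\{h \in D : w_m(h) \ge n\} = \mu_n/J_m \qquad (m = i,j,l). \]
If $h \in D$ and $w_i(h) < n \le w_j(h)$, then $h \in S_{ij}$, so $h \in S_{jl}$, so $w_l(h) \ge n+1$.
Hence
\[ \mu_n (J_j^{-1} - J_i^{-1}) \le \mu_{n+1} J_l^{-1} \]
for large $n$.
As $J_j < J_i$, this bounds $k_n = \mu_n/\mu_{n+1}$.
\end{proof}

\noindent
Lemma~\ref{lem:diff} is our substitute for generic strict differentiability.

\begin{lem}
\label{lem:diff}
Let $O \subseteq M^k$ be open and $\Phi : O \times B_l(e) \to W$ be $\emptyset$-definable, with $v(\Phi(\tau,h)) \ge v(h)$ throughout.
Suppose $\tau \in O$ is generic and $n \in \N$.
Then for all $(\tau',h)$ in some neighbourhood of $(\tau,e)$ we have
\[ v(\Phi(\tau',h),\Phi(\tau,h)) \ge v(h)+n. \]
\end{lem}

\begin{proof}
For arbitrary $\tau,\tau' \in O$ let $X_{\tau,\tau'}$ be the set of $h$ satisfying this inequality.
Let $\kappa$ bound $(k_m)$.
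For fixed $h$ the relation $h \in X_{\tau,\tau'}$ is an equivalence relation on $O$ with at most $\kappa^n$ classes.
The same is then true of the relation $X_{\tau,\tau'} \in q$, for any ultrafilter $q$ converging to $e$.
By Lemma~\ref{lem:germs}$(3)$ the equivalence relation ``$X_{\tau,\tau'}$ is a neighbourhood of $e$'' has finitely many classes.
Choose representatives $\tau_i$.
The countably many definable sets $\{\tau : B_m(e) \subseteq X_{\tau,\tau_i}\}$ cover $O$, and the conclusion holds at every interior point of one of them.
By Lemma~\ref{lem:boundary} the $\emptyset$-definable set of points at which the conclusion holds is dense.
So it contains all generic points.
\end{proof}

\subsection{Shifts of the value set}
Addition on $\N$ need not be definable.
We use $\psi$ to produce a replacement.
Let $(u,t,a) \in W \times U \times B$ be generic.
For $t' \in U$ and $h \in B_r(e)$ put
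\[ w_{t'}(h) = v(\phi_{u,t,t'}(ah),\phi_{u,t,t'}(a)), \qquad \sigma_{t'}(m) = \min\{w_{t'}(h) : v(h) \ge m\}. \]
Then $\sigma_{t'}$ is nondecreasing and $\sigma_{t'}(m) \ge m$.

\begin{lem}
\label{lem:contract}
With this notation:
\begin{enumerate}
\item Given $n$, if $t'$ is close enough to $t$ then $w_{t'}(h) \ge v(h)+n$ for all $h$ near $e$.
\item If $t'$ is generic over $(u,t,a)$ then $\sigma_{t'}(m)-m$ is bounded.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\phi = \phi_{u,t,t'}$ and $u' = \phi(a)$, so $u\,\psi_{t'}(a) = u'\psi_t(a)$.
Let
\[ \Phi(y,s,x,h) = (y\,\psi_s(x)) \backslash (y\,\psi_s(xh)), \]
and note that $v(\Phi(y,s,x,h)) = v(h)$.
By \eqref{eq:angle},
\[ w_{t'}(h) = v(\Phi(u,t',a,h),\Phi(u',t,a,h)). \]
As $t'$ tends to $t$, both $(u,t',a)$ and $(u',t,a)$ tend to $(u,t,a)$.
So $(1)$ follows from Lemma~\ref{lem:diff}.

In $(2)$ the point $a$ is generic over $(u,t,t')$, so $J = J_\phi(a)$ is defined.
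Write $\sigma = \sigma_{t'}$.
As $\phi$ maps $B_m(a)$ into a ball of level $\sigma(m)$, for large $m$ we have $J\mu_m \le \mu_{\sigma(m)} \le 2^{m-\sigma(m)}\mu_m$.
\end{proof}

\begin{lem}
\label{lem:shifts}
There is a definable family $\Sigma$ of nondecreasing functions $\N \to \N$ such that $\sigma(m)-m$ is nonnegative and bounded for each $\sigma \in \Sigma$, while $\liminf_m (\sigma(m)-m)$ is unbounded as $\sigma$ varies.
Furthermore every infinite definable subset of $\N$ has bounded gaps.
\end{lem}

\begin{proof}
Let $U'$ be the definable open set of $t'$ near which the germ of $w_{t'}$ at $e$ is constant, and $\Sigma = \{\sigma_{t'} : t' \in U'\}$.
Each $t' \in U'$ gives the same germ as some point generic over $(u,t,a)$.
By Lemma~\ref{lem:constant-germ} $U'$ is dense.
So the first claim follows from Lemma~\ref{lem:contract}.

Choose $\sigma_1,\sigma_2,\ldots \in \Sigma$ with
\begin{equation}
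\label{eq:sigma}
\liminf_m(\sigma_{i+1}(m)-m) > \limsup_m(\sigma_i(m)-m).
\end{equation}
Let $P \subseteq \N$ be infinite and definable, and put $P_i = \bigcup_{m \in P}[m,\sigma_i(m)]$.
Suppose $i<j$.
If $m \in P$ is large and is followed by a sufficiently long gap, then $\sigma_j(m) \in P_j \setminus P_i$.
So if $P$ had unbounded gaps, the uniformly definable sets $\{h : v(h) \in P_i\}$ would have distinct germs at $e$.
This contradicts Lemma~\ref{lem:germs}.
\end{proof}

\subsection{Tangent groups}
Let $\Sa M \prec \Sa N$ be $\aleph_1$-saturated, and write $X^*$ for the extension to $\Sa N$ of a definable set $X$.
Fix $\nu \in \N^* \setminus \N$.
Note that $\{\sigma(\nu) : \sigma \in \Sigma\}$ is a cofinal subset of $\nu + \N$.
For $x,y \in W^*$ write $x \equiv y$ if $v(x,y) \ge \nu+n$ for all $n \in \N$, and let $[x]$ be the class of $x$.
For $c \in W$ we set
\[ T_c = B_\nu(c)/{\equiv}. \]
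Then $v - \nu$ induces an ultrametric on $T_c$ with no isolated points.
It is complete by saturation and totally bounded by Lemma~\ref{lem:branching}, so $T_c$ is compact.
An $\Sa M$-definable $1$-Lipschitz map $f$ from a neighbourhood of $c$ to $W$ induces a $1$-Lipschitz map $\jac f : T_c \to T_{f(c)}$, its \textbf{differential}.
Taking differentials respects composition.

\begin{lem}
\label{lem:tangent}
If $c$ is generic then $T_c$ is a compact abelian group with zero $[c]$, in which $[x] + [ch] = [xh]$ for $x \in B_\nu(c)$ and $h \in B_\nu(e)$.
If $f$ is $1$-Lipschitz and definable over $s$, the point $c$ is generic over $s$, and $f(c)$ is generic, then $\jac f : T_c \to T_{f(c)}$ is a homomorphism.
\end{lem}

\noindent
The proof of the first claim is a version of the Eckmann--Hilton argument.

\begin{proof}
Write $c = ab$ with $(a,b)$ generic.
Apply Lemma~\ref{lem:diff} at $(x,y) = (a,b)$ to the functions $(xy)\backslash((xh)y)$ and $(xy)\backslash(x(yh))$.
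Let $\alpha(h)$ and $\beta(h)$ be their values at $(a,b)$, so $\alpha$ and $\beta$ are isometries of $W$ fixing $e$.
For all $x \in B_\nu(a)$, $y \in B_\nu(b)$, and $h \in B_\nu(e)$ we get
\[ (xh)y \equiv (xy)\alpha(h) \quad\text{and}\quad x(yh) \equiv (xy)\beta(h). \]
Applying these in the two possible orders shows that, for $h,h' \in B_\nu(e)$,
\[ ((xy)\alpha(h))\beta(h') \equiv (xh)(yh') \equiv ((xy)\beta(h'))\alpha(h). \]
Here $xy$ ranges over $B_\nu(c)$, and $\alpha,\beta$ permute $B_\nu(e)$.
So the isometries $[x] \mapsto [xh]$ of $T_c$, for $h \in B_\nu(e)$, commute with one another.
They generate a transitive abelian group, which must act regularly.
Evaluation at $[c]$ gives the required group structure.
It is a topological group, as its translations are isometries.

For the second claim apply Lemma~\ref{lem:diff} at $c$ to $f(x) \backslash f(xh)$.
For $x \in B_\nu(c)$ and $h \in B_\nu(e)$ we get $f(xh) \equiv f(x)(f(c) \backslash f(ch))$.
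This says that $\jac f([x]+[ch]) = \jac f[x] + \jac f[ch]$.
\end{proof}

\noindent
For the rest of this section we fix a generic $c \in W$ and write $T = T_c$.

\begin{lem}
\label{lem:open}
The image in $T$ of an $\Sa N$-definable $X \subseteq B_\nu(c)$ is finite or has interior.
\end{lem}

\begin{proof}
The image $Y$ is closed by saturation.
Suppose it is infinite and nowhere dense, and fix $k$.
Choose $p_1,\ldots,p_k \in X$ and $n \in \N$ such that the balls $B_{\nu+n}(p_i)$ are disjoint.
Finitely many translates of $Y$ and $-Y$ cannot cover an open set.
So we can successively choose $h_1,\ldots,h_k \in B_{\nu+n}(e)$ such that $[p_i] + [ch_j] - [ch_{j'}] \notin Y$ for all $i$ and all $j \ne j'$.
Then the sets $B_{\nu+n}(p_i)$ and $Xh_j$ and the points $p_ih_j$ form a $k$-grid.
This contradicts dp-minimality of $\Sa N$.
\end{proof}

\subsection{The ring of differentials}
Let $R$ be the set of group endomorphisms of $T$ which have the form $\jac g$, where $g$ is an $\Sa M$-definable $1$-Lipschitz map on a neighbourhood of $c$ with $g(c)=c$.
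The definable $1$-Lipschitz operations $x \oplus y = x(c \backslash y)$ and $x \ominus y = x/(c \backslash y)$ induce addition and subtraction on $T$.
So $R$ is a unital subring of the endomorphism ring of $T$.
Its elements are $1$-Lipschitz, so it is a topological ring under uniform convergence.

\begin{lem}
\label{lem:injective}
Every nonzero element of $R$ is injective.
\end{lem}

\begin{proof}
Let $\jac g \in R$, with $g$ defined on $B_l(c)$.
With $\sigma_i$ as in \eqref{eq:sigma}, put
\[ S_i = \{ h \in B_l(e) \setminus \{e\} : v(g(ch),c) \ge \sigma_i(v(h)) \}. \]
The germs of the $S_i$ at $e$ decrease.
By Lemma~\ref{lem:germs} they are eventually equal to the germ of a single $S = S_{i_0}$.
So if $v(h) \in \nu+\N$, then $\jac g[ch] = 0$ if and only if $h \in S^*$.
In particular the kernel of $\jac g$ is the image of the $\Sa N$-definable set $\{c\} \cup \{ch : h \in S^* \cap B_\nu(e)\}$.

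Suppose the kernel is nonzero.
Then $v(S)$ is infinite, so it has bounded gaps by Lemma~\ref{lem:shifts}.
Thus $v(S^*)$ contains infinitely many elements of $\nu+\N$, and the kernel is infinite.
By Lemma~\ref{lem:open} it is an open subgroup.
So for some $n$, every $h$ with $v(h) \in \nu+n+\N$ lies in $S^*$.
The definable set $\{v(h) : h \ne e,\ h \notin S\}$ therefore omits arbitrarily long intervals, and is finite by Lemma~\ref{lem:shifts}.
So $S$ contains a punctured neighbourhood of $e$, and $\jac g = 0$.
\end{proof}

\noindent
Fix $z \in W^*$ with $v(z,c) = \nu$.
By Lemma~\ref{lem:injective} $R$ has no zero divisors, and evaluation at $[z]$ is an injective additive map $R \to T$.

\begin{lem}
\label{lem:definable}
For any formula $\vartheta$ with parameters from $M$, the set of tuples $b$ from $M$ such that $\Sa N \models \vartheta(b,\nu)$ is $\Sa M$-definable.
If $(g_b)$ is a definable family of $1$-Lipschitz maps $B_l(c) \to W$ fixing $c$, then the relation $\jac g_b = \jac g_{b'}$ is definable.
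\end{lem}

\begin{proof}
Whether $z$ satisfies $\vartheta(b,v(x,c))$ depends only on the germ at $c$ of the subset of $W$ defined by this formula.
So the first claim follows from Lemma~\ref{lem:germs}.
For the second, $\jac g_b = \jac g_{b'}$ if and only if for every $\sigma \in \Sigma$ we have $v(g_b(x),g_{b'}(x)) \ge \sigma(\nu)$ for all $x \in B_\nu(c)$.
\end{proof}

\begin{lem}
\label{lem:family}
There are a disc $D \subseteq W$ and a definable family $(g_s : s \in D)$ of isometries of $B_r(c)$ fixing $c$, such that the $\jac g_s$ are pairwise distinct and all but countably many of them lie in $R$.
There is also a nonzero $\pi \in R$ with $\pi^n \to 0$.
\end{lem}

\begin{proof}
Let $\lambda_{x,y}$ be left multiplication by $y/x$, which takes $x$ to $y$.
If $(x,y)$ is generic then $x$ is generic over $y/x$, so $\jac\lambda_{x,y} : T_x \to T_y$ is a homomorphism by Lemma~\ref{lem:tangent}.
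For $\tau = (u,t,a) \in W \times U \times B$ put $b = u\,\psi_t(a)$ and
\[ g_\tau(x) = \lambda_{b,c}\big(u\,\psi_t(\lambda_{c,a}(x))\big). \]
This is an isometry of $B_r(c)$ fixing $c$.
If $\tau$ is generic over $c$, then $(c,a)$ and $(b,c)$ are generic and $a$ is generic over $(u,t)$.
So $\jac g_\tau$ is a composite of three homomorphisms, and lies in $R$.

Now let $(u,t,t',a)$ be generic over $c$, and put $\phi = \phi_{u,t,t'}$ and $u' = \phi(a)$.
The map $(u,t,t',a) \mapsto (u',t,t',a)$ is a $\emptyset$-definable homeomorphism of $W \times U^2 \times B$.
So $\tau_1 = (u,t',a)$ and $\tau_2 = (u',t,a)$ are each generic over $c$.
They give the same $b$, and \eqref{eq:angle} yields
\[ v(g_{\tau_1}(x),g_{\tau_2}(x)) = v(\phi(\lambda_{c,a}(x)),\phi(a)). \]
By Lemma~\ref{lem:contract}$(2)$ the minimum of the right side over $x \in B_\nu(c)$ lies in $\nu+\N$.
So $\pi := \jac g_{\tau_1} - \jac g_{\tau_2}$ is nonzero.
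If $t'$ is close to $t$, Lemma~\ref{lem:contract}$(1)$ shows that $\pi$ raises valuations in $T$ by at least one, so $\pi^n \to 0$.

Such pairs $\tau_1,\tau_2$ occur in every nonempty open subset of $W \times U \times B$.
So no class of the equivalence relation $\jac g_\tau = \jac g_{\tau'}$ has interior.
This relation is definable by Lemma~\ref{lem:definable}.
Name it and $c$, and apply Lemma~\ref{lem:equiv} at a generic $\tau$.
Varying one coordinate of $\tau$ in a disc gives the required family, since all but countably many of the resulting tuples are generic.
\end{proof}

\begin{lem}
\label{lem:ring}
Evaluation at $[z]$ is a topological isomorphism from $(R,+)$ onto an open subgroup of $T$.
There are a clopen $D_0 \subseteq W$ and a homeomorphism $D_0 \times \{1,\ldots,m\} \to R$ under which the ring operations are definable.
\end{lem}

\begin{proof}
Let $(g_s : s \in D)$ be as in Lemma~\ref{lem:family}.
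Call $s \in D$ \emph{good} if for each $\sigma \in \Sigma$ there is a disc $D' \subseteq D$ containing $s$ such that
\[ v(g_{s'}(x),g_s(x)) \ge \sigma(\nu) \quad\text{for all } s' \in (D')^* \text{ and } x \in B_\nu(c). \]
The set of good points is definable by Lemma~\ref{lem:definable}.
Lemma~\ref{lem:diff}, applied to $c \backslash g_s(ch)$, shows that every point generic over the parameters of the family is good.
So only finitely many points are not good, and after shrinking $D$ all points are good.

Then $s \mapsto \jac g_s$ is continuous for uniform convergence.
A limit of endomorphisms is an endomorphism, so $\jac g_s \in R$ for all $s \in D$.
Hence $\theta(s) := \jac g_s[z]$ is a continuous injection $D \to T$.
By compactness each $s' \in D^*$ is infinitely close to some $s \in D$, and then $g_{s'}(z) \equiv g_s(z)$ by goodness.
So $\theta(D)$ is the image of the $\Sa N$-definable set $\{g_{s'}(z) : s' \in D^*\}$.
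By Lemma~\ref{lem:open} it contains a coset of an open subgroup of $T$.
Let $D_0$ be the preimage of this coset under $\theta$.

It follows that $R[z]$ is an open subgroup of $T$, and is a disjoint union of finitely many translates of $\theta(D_0)$.
So there are $\jac f_1,\ldots,\jac f_m \in R$ such that $(s,j) \mapsto \jac(g_s \oplus f_j)$ is a continuous bijection $D_0 \times \{1,\ldots,m\} \to R$.
By compactness both this map and evaluation $R \to R[z]$ are homeomorphisms.
Sums and products are represented by $\oplus$-sums and composites of the maps $g_s \oplus f_j$.
So the ring operations are definable by Lemma~\ref{lem:definable}.
\end{proof}

\noindent
We can now prove Proposition~\ref{prop:field}.

\begin{proof}
We regard $R$ as a definable compact ring.
By Lemma~\ref{lem:ring} and (H3), every infinite definable subset of $R$ has interior.
So every infinite definable additive subgroup is open.
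Let $\pi$ be as in Lemma~\ref{lem:family}.
Its powers are nonzero and tend to zero, so there are infinitely many of them.
The centralizer of $\pi$ is therefore open.
For any $x \in R$ it contains $x\pi^n$ for large $n$, so $(x\pi - \pi x)\pi^n = 0$.
Thus $\pi$ is central.
Now the centre is infinite, hence open, and the same cancellation shows that $R$ is commutative.

For $x \ne 0$ the ideal $xR$ is infinite, hence open, and so contains a power of $\pi$.
Thus $K = R[\pi^{-1}]$ is the fraction field of $R$, and the ideals $\pi^nR$ form a neighbourhood basis at zero in $R$.
They define a ring topology on $K$ in which $R$ is compact and open.
The geometric series shows that $1+\pi^nR$ is a multiplicative group for $n \ge 1$, so inversion is continuous.
Hence Fact~\ref{fact:local} applies to $K$.
If $K$ had characteristic $p$, then $\{x^p : x \in R\}$ would be an infinite definable set with empty interior.
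So $K$ is a finite extension of some $\Q_p$.

The field $K$ is interpretable in the ring $R$.
Its valuation ring $\Cal O$ is definable, being a finite union of additive cosets of $R$.
Sending $x \in \Cal O$ to $px$ and $x \notin \Cal O$ to $1+x^{-1}$ gives a definable open embedding $K \to \Cal O$.
Composing with maps $x \mapsto x_0 + p^nx$, we embed $K$ onto arbitrarily small open neighbourhoods of a point of $D_0$.
The translations of $W$ carry these to any other point.
\end{proof}

\section{The trichotomy}
\label{section:proof}
\noindent
We drop the assumptions of Section~\ref{section:generic} and prove Theorem~\ref{thm:A}.

\begin{proof}
We first check that the cases are exclusive.
In $(2)$ and $(3)$ addition witnesses non-triviality.
Suppose that both hold.
We may take $a$ to be the zero of the field.
The field polynomial $f(s,t,x) = sx+t$ is then affine, in the sense of the group in $(2)$, near some point $(s,t,x)$.
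Choose $(s',t') \ne (s,t)$ nearby with $f(s',t',x) = f(s,t,x)$.
Affineness gives $f(s',t',x') = f(s,t,x')$ for all $x'$ near $x$, which is impossible in a field.
\medskip

\noindent
Now let $F : U^2 \to M$ witness that $a$ is non-trivial.
All points of the definable open set $O = U \cup F(U^2)$ are $\sim$-equivalent to $a$.

Suppose first that for each $x \in O$ the function $d(x,\cdot)$ is locally constant on a punctured neighbourhood of $x$.
Then we can shrink $U$ to a compact open metric ball about $a$.
This makes $O$ compact, and the structure induced on $O$ satisfies the assumptions of Section~\ref{section:generic}.
Proposition~\ref{prop:loop} gives a valued loop $W \subseteq O$.
If some valued loop on a subset of $W$ has a transverse family, then Proposition~\ref{prop:field} gives $(3)$ at its points, with arbitrarily small neighbourhoods, and hence at $a$.
Otherwise Propositions~\ref{prop:group} and~\ref{prop:linear} give a linear profinite group on a clopen subset of $W$.
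Transporting a small open subgroup to $a$ gives $(2)$ and the last claim of the theorem.
\medskip

\noindent
Suppose now that for some $x \in O$ the function $f = d(x,\cdot)$ is locally constant on no punctured neighbourhood of $x$.
The definable set of points of $O$ at which $f$ is not locally constant is infinite.
So it contains a definable compact set $C_0$ with interior.
The fibres of $f$ in $C_0$ have empty interior and are therefore finite.
Fix a countable basis of $C_0$ consisting of definable sets.
Each $y \in C_0$ is the only point of its fibre in some basic set.
As $C_0$ is uncountable, one basic set works for infinitely many $y$.
By (H3), $f$ is injective on a definable compact $C \subseteq C_0$ with interior.

So $f$ maps $C$ homeomorphically onto a compact subset of $\R$, and the pulled back order is definable by (H1).
The endpoints of the components of $\R \setminus f(C)$ pull back to a countable definable set, which must be finite.
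Thus $f(C)$ is a finite union of points and closed intervals.
It follows that some order interval $I \subseteq C$ is open in $M$ and homeomorphic to $\R$.
As the points of $I$ are equivalent to $a$, we may suppose $a \in I$.
By (H3) the structure induced on $I$ is o-minimal.
As $F(a,a) \sim a$, after shrinking $U$ and composing $F$ with a definable homeomorphism we may suppose that $U$ is an interval in $I$ and that $F$ takes values in $I$.
Then $F$ is strictly monotone in each variable, and Fact~\ref{fact:ps} gives $(2)$ or $(3)$.
\end{proof}

\section{Dp-minimal expansions of $\zp$ and of $(\Z,+)$}
\label{section:integers}
\noindent
Let $v$ be the generalized valuation given by a chain $(A_n)$, let $G = \varprojlim \Z/A_n$, and let $G_n$ be the closure of $A_n$ in $G$.
We extend $v$ to $G$ and put $d(x,y) = 2^{-v(x-y)}$.
When $A_n = p^n\Z$ we get $\zp$.

\begin{lem}
\label{lem:H3}
Every dp-minimal expansion of $(G,+,v)$ satisfies \textup{(H3)}.
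\end{lem}

\begin{proof}
Suppose a definable $Y \subseteq G$ is infinite and nowhere dense.
Given $k$, choose $p_1,\ldots,p_k \in Y$ distinct modulo some $G_n$.
Then choose $h_1,\ldots,h_k \in G_n$ with $p_i+h_j-h_{j'} \notin Y$ for all $i$ and $j \ne j'$.
The sets $p_i + G_n$ and $Y+h_j$ and the points $p_i + h_j$ form a $k$-grid, a contradiction.
So it suffices to show that the boundary of a definable $X \subseteq G$ contains no ball.

Suppose it contains a ball $B$.
By Lemma~\ref{lem:germs} the sets $X-a$ have finitely many germs at $0$.
So $B$ is a countable union of sets $Y$, for each of which there is $n$ such that $(X-a) \cap G_n$ is independent of $a \in Y$.
By Baire's theorem one such $Y$ is dense in a coset $C \subseteq B$ of some $G_l$ with $l \ge n$.
The stabilizer $H$ of $X \cap C$ in $G_l$ is definable and contains all differences of points of $Y \cap C$.
So $H$ is dense in $G_l$.
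If it had infinite index, its cosets and the balls would give $k$-grids for all $k$.
Hence $H$ contains $mG_l$ for some $m \ge 1$, and this subgroup is open as $G_l$ is procyclic.
So $H = G_l$, and $X$ contains or omits $C$, a contradiction.
\end{proof}

\begin{prop}
\label{prop:procyclic}
In any dp-minimal expansion of $(G,+,v)$ exactly one of the following holds.
\begin{enumerate}
\item The group $(G,+)$ is linear.
\item There is a prime $p$ such that $[G_n : G_{n+1}]$ is a bounded power of $p$ for large $n$, and an open subset of $G$ is a definable field topologically isomorphic to $\Q_p$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:H3} the assumptions of Section~\ref{section:generic} hold, and $(G,+,v)$ is a valued loop.
The cases are exclusive by Theorem~\ref{thm:A}.
If there is no transverse family then Proposition~\ref{prop:linear} gives $(1)$.

Otherwise we apply Section~\ref{section:field} with $W = G$.
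The indices $k_n = [G_n : G_{n+1}]$ are bounded.
The group $T$ is isomorphic to the inverse limit of the finite cyclic groups $G^*_\nu/G^*_{\nu+n}$.
By Lemma~\ref{lem:ring} it has an open subgroup isomorphic to $(R,+) \cong \Z_p^{[K:\Q_p]}$.
So $K = \Q_p$, and $k_{\nu+n}$ is a power of $p$ for all large $n \in \N$.
The set of $m$ for which $k_m$ is not a power of $p$ is definable, as $(k_m)$ is bounded.
We have just seen that it omits arbitrarily long intervals, so it is finite by Lemma~\ref{lem:shifts}.
\end{proof}

\noindent
We now prove Theorem~\ref{thm:B}.

\begin{proof}
Suppose $\Z_p$ is linear in $\Sa Y$.
We describe a definable $X \subseteq \Z_p^n$ by induction on $n$, the case $n=0$ being trivial.
The interior of $X$ is open in $\Q_p^n$.
By Lemma~\ref{lem:boundary} and (L2) the rest of $X$ is covered by finitely many cosets $b+L$, with $L$ a closed nowhere dense definable subgroup.
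Such an $L$ is a $\Z_p$-submodule, so it is open in its span $V$, and $l := \dim V < n$.
Some coordinate projection maps $b+V$ bijectively onto $\Q_p^l$.
Apply induction to the projection of $X \cap (b+L)$ and pull back.
This gives the first part of $(1)$.

Suppose also that an infinite field is definable on $F \subseteq \Z_p^n$.
Write $F$ as a finite union of nonempty relatively open subsets of affine subspaces, and let $l \ge 1$ be the largest of their dimensions.
Let $I \subseteq F^2 \times F^2$ be the incidence relation $y = sx+t$ between lines $(s,t)$ and points $(x,y)$ of this field.
As $I$ projects onto $F^3$, it contains a nonempty relatively open subset of an affine space $A$ of dimension at least $3l$.
The projections of $A$ to the line coordinates and to the point coordinates have dimension at most $2l$.
So $A$ is parallel to nonzero vectors of the forms $(\xi,0)$ and $(0,\eta)$.
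A small parallelogram in $A \cap I$ then gives two distinct lines through two distinct points, a contradiction.

By Proposition~\ref{prop:procyclic} it remains to prove the last claim.
Let $\Sa K$ be the structure induced on the copy of $\Q_p$, which is dp-minimal.
For suitable $b$ and $n$, the $\Sa Y$-definable injection $\iota(x) = b+p^nx$ maps $\Z_p$ into the domain of $\Sa K$.
So $\iota$ identifies $(\Z_p,+)$ with a $\Sa K$-definable group, and the $\Sa Y$-definable sets with the $\Sa K$-definable subsets of the powers of that group.
\end{proof}

\noindent
Finally we recall the completion, following \cite[Section~11]{W}, and prove Theorem~\ref{thm:C}.
Let $\Sa Z$ be a dp-minimal expansion of $(\Z,+,v)$ and $\Sa Z \prec \Sa N$ be highly saturated.
The subgroup $\mathbf{Inf} = \{a \in N : v(a) \ge n \text{ for all } n \in \N\}$ is the preimage of a convex subset of the value set, so it is externally definable.
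By saturation $N/\mathbf{Inf}$ is canonically isomorphic to $G$.
The \textbf{completion} $\Sq Z$ is the structure induced on $G$ by $\Sh N$.
It expands $(G,+,v)$ and defines the closure in $G^n$ of each $\Sa Z$-definable subset of $\Z^n$.

\begin{proof}
By Fact~\ref{fact:shelah} $\Sh N$ is dp-minimal, hence so is $\Sq Z$.
Apply Proposition~\ref{prop:procyclic}, noting that $[A_n : A_{n+1}] = [G_n : G_{n+1}]$ and that $\Sh N$ interprets $\Sq Z$.
\end{proof}

\section{Two questions}
\label{section:questions}
\noindent
The proof of Theorem~\ref{thm:A} uses dp-minimality only through Lemmas~\ref{lem:germs}, \ref{lem:finite}, and~\ref{lem:open}.
On the ordered real line (H2) follows from (H3).
Does the trichotomy hold under (H1) and (H3) alone?
\medskip

\noindent
The theorem of Peterzil and Starchenko applies to o-minimal structures on arbitrary dense orders, whereas Theorem~\ref{thm:A} concerns structures on locally compact spaces.
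We used compactness, Baire category, and measure in an essential way.
Is there a first-order completeness condition under which the trichotomy holds for dp-minimal structures on arbitrary ultrametric spaces with finite branching?

\end{document}
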